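\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{\bf Log-Concavity at the Optimum, With Applications to Random Assignment and the KPZ Scaling Relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The optimal value of a random optimization problem often fluctuates far less than general concentration inequalities suggest, and little is known about its distribution on the scale of its own standard deviation. We show that symmetry determines much of this shape. If the weights are log-concave and their symmetries act transitively on the feasible solutions, the optimal value is log-concave. This answers a question of W\"astlund on the random assignment problem, and also covers travelling salesman tours and spin glass ground states. A version of the argument tolerates a quadratic penalty. For directed polymers in continuous space with a finite-range Gaussian environment, in every dimension and at every temperature including zero, it shows that the annealed law of the path is log-concave and that the free energy has exponential tails on the scale of one plus its standard deviation. We deduce the KPZ relation $\chi=2\xi-1$ for these polymers, with the exponents defined as upper limits and with no unproved hypothesis.
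\end{abstract}

\section{Introduction}

The problem of describing the best of many dependent random alternatives arises in combinatorial optimization, statistics and statistical physics. In the random assignment problem, for example, the rows of a random cost matrix are matched to its columns at least total cost. In a directed polymer, a path trades an elastic cost against a random potential.

For assignment with exponential costs, W\"astlund (2026) gives a recursion for the exact distribution of the optimum. He observes that the density for $3\times3$ matrices appears to be log-concave, and leaves open whether this holds in general and whether there is a simple reason for it.

For polymers, a central prediction concerns two exponents. A path of length $L$ should wander a distance $L^{\xi}$, its energy should fluctuate by $L^{\chi}$, and in every dimension
\begin{equation}\label{kpz}
\chi=2\xi-1.
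\end{equation}
The relation is named after Kardar, Parisi and Zhang (1986). Chatterjee (2013) proves it for first-passage percolation, and Auffinger and Damron (2013) for polymers, assuming that exponents defined by exponential moments agree with exponents defined by low moments. Such assumptions have been hard to verify without an exact solution. Basu, Sidoravicius and Sly (2023) obtain an unconditional version of the relation for rotationally invariant models in the plane.

In this paper, we treat both questions by one method. We single out a feasible solution, measure every competitor relative to it, and use a symmetry of the weights to move it to a fixed position. The resulting integrand is log-concave. When the feasible set is a single orbit, this shows that the optimum is log-concave (Theorem~\ref{orbit}), which settles W\"astlund's question for all matrix sizes and all log-concave cost distributions.

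In addition, we show that the method survives a quadratic penalty, although the penalty breaks the symmetry (Theorem~\ref{quad}). For Gaussian polymers this supplies the missing comparison between high and low moments, and leads to a proof of (\ref{kpz}) in every dimension (Theorem~\ref{poly}). To our knowledge, exponential concentration at the scale of the standard deviation was not previously known for a polymer model in general dimension at all temperatures.

\section{The fluctuation problem}

\subsection{The Pr\'ekopa--Borell framework}\label{frame}

A function $g\ge0$ is log-concave if $\log g$, with values in $[-\infty,\infty)$, is concave. A random vector is log-concave if it has a log-concave density on the affine hull of its support; constants are included. A random element of a separable Fr\'echet space, such as $C(\R^N)$ with locally uniform convergence, is log-concave if all its finite-dimensional continuous linear images are. Gaussian elements are log-concave.

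We use three standard facts (Pr\'ekopa, 1973; Borell, 1974). Throughout, $\|\cdot\|_p$ is the $L^p$ norm of a random variable.
\begin{enumerate}
\item[(F1)] If $X$ is log-concave and $g(x,y)$ is Borel and jointly log-concave, with $y\in\R^k$, then $y\mapsto\E g(X,y)$ is log-concave. Integrating out coordinates of $y$ against Lebesgue measure also preserves log-concavity.
\item[(F2)] Linear images, independent products and weak limits of log-concave random vectors are log-concave.
\item[(F3)] If $X$ is a log-concave vector and $\mathcal N$ is a seminorm, then $\|\mathcal N(X)\|_p\le Cp\,\E \mathcal N(X)$ for $p\ge1$, with $C$ absolute.
\end{enumerate}
Following D\"umbgen, Kolesnyk and Wilke (2017), we call a real random variable $T$ \emph{bi-log-concave} if both $\PP(T\le y)$ and $\PP(T>y)$ are log-concave in $y$. We write $G$ for a standard Gumbel variable, $\PP(G\le y)=\exp(-e^{-y})$, independent of everything else.

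\subsection{Earlier results}

For assignment, Aldous (2001) identified the limiting mean, and Mordant (2026) proves a central limit theorem. Neither result addresses the shape of the density at finite size. Baslingker and Krishnapur (2024) obtain log-concavity of extreme eigenvalues by restricting a joint density to an ordered chamber and integrating. This is the closest precedent we know for Theorem~\ref{orbit}.

For the scaling relation, Newman and Piza (1995) proved a form of $\chi\ge2\xi-1$. Auffinger and Damron (2014) simplified Chatterjee's conditional proof of equality. Alexander (2023) derives geometric consequences from hypotheses that include exponential concentration at the scale of the standard deviation. Basu et al.\ (2023) prove stretched exponential concentration at that scale for their planar models.

The work closest to Theorem~\ref{poly} is Dembin, Elboim, Hadas and Peled (2024), who study zero-temperature models of the same form and prove versions of the scaling relation. Their upper and lower bounds on the energy fluctuation involve different moments of the displacement, taken at all dyadic distances from the endpoints. We use their main tool, a shift identity known in physics as statistical tilt symmetry (Schulz, Villain, Br\'ezin and Orland, 1988).

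\subsection{Why convexity is not enough}

A maximum $M$ of affine functions of a log-concave vector is convex, so $\PP(M\le y)$ is log-concave by (F1). This controls one tail; see Paouris and Valettas (2018) for a strong Gaussian version. It says little about the other.

Two toy examples illustrate the difficulty. If $X$ is standard normal and $a$ is large, $\max(X,a)$ has no exponential tail bound, uniform in $a$, on the scale of its standard deviation. If $X_1,X_2$ are independent standard exponentials, $\min(X_1,1+X_2)$ has a bimodal density. In both cases the alternatives play different roles, which is what our symmetry assumptions exclude.

\section{Solution-centred method}

Section~\ref{so} treats feasible sets that form one orbit, Section~\ref{qp} adds a quadratic penalty, and Section~\ref{tails} gives the resulting moment bounds. Proofs are in the appendix.

\subsection{A single orbit}\label{so}

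\begin{thm}\label{orbit}
Let $X$ be a log-concave vector in $\R^N$. Let $\mathcal K\subset\R^N$ be an orbit of a compact group $\Gamma$ of linear maps, and suppose $\gamma^{\top}X$ has the law of $X$ for every $\gamma\in\Gamma$. Then $M=\max_{v\in\mathcal K}\langle X,v\rangle$ is log-concave.

Moreover, let $\nu$ be the invariant probability measure on $\mathcal K$, and put $Z=\int e^{\beta\langle X,v\rangle}d\nu(v)$ for $0<\beta<\infty$. Then $\log Z+G$ has a log-concave density.
\end{thm}

For a finite orbit without ties the reason is short. By symmetry, $M$ is independent of which solution is optimal. Given that $v_0$ is optimal, $X$ is restricted to a convex cone, on which $M$ is the linear function $\langle X,v_0\rangle$. The proof in the appendix is a smoothed form of this argument that also handles ties and continuous groups.

\subsection{A quadratic penalty}\label{qp}

Let $V$ be a finite-dimensional Euclidean space. Let $W$ be a log-concave random element of $C(V)$ such that, almost surely, $W(\phi)=o(\|\phi\|^2)$ as $\|\phi\|\to\infty$. For $0<\beta<\infty$ define
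\[
H(\phi)=\tfrac12\|\phi\|^2+W(\phi),\qquad Z=\int_Ve^{-\beta H(\phi)}d\phi,\qquad F=-\beta^{-1}\log Z.
\]
Let $\mu$ be the random probability measure with density $e^{-\beta H}/Z$, and let $\Phi$ be a draw from $\mu$. The law of $\Phi$ always means the annealed law, averaged over $W$. For $\beta=\infty$, let $F=\min H$, let $\Phi$ be the minimizer, put $\mu=\delta_\Phi$, and read $1/\beta$ as $0$.

We call $W$ stationary if $W(\phi+\cdot)$ has the law of $W$ for each $\phi$. It has stationary increments if the law of $W(\phi+\cdot)-W(\phi)$ does not depend on $\phi$.

\begin{thm}\label{quad}
Let $0<\beta\le\infty$.
\begin{enumerate}
\item[(i)] If $W$ has stationary increments, then $H$ almost surely has a unique minimizer, and $\Phi$ is log-concave.
\item[(ii)] If $W$ is stationary, then $-F+G/\beta$ is bi-log-concave.
\end{enumerate}
\end{thm}

The quadratic form matters because
\begin{equation}\label{centre}
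H(\phi+u)-H(\phi)=\tfrac12\|u\|^2+\langle\phi,u\rangle+W(\phi+u)-W(\phi)
\end{equation}
is jointly affine in the solution $\phi$ and the environment $W(\phi+\cdot)$ seen from it.

Part (i) with $V=\R$ and $W$ a two-sided Brownian motion recovers the log-concavity of Chernoff's density (Balabdaoui and Wellner, 2014). It gives the same conclusion for multivariate Gaussian fields with stationary increments, such as those that arise in cube-root asymptotics (Kim and Pollard, 1990).

\subsection{Concentration and anti-concentration}\label{tails}

\begin{cor}\label{mom}
In the setting of Theorem~\ref{quad}(ii), $F$ has a finite standard deviation $\sigma$. There is an absolute constant $C$ such that, for all $p\ge1$, $x\in\R$ and $K\ge0$,
\begin{align}
\|F-\E F\|_p&\le Cp\,(\sigma+1/\beta),\label{conc}\\
\sigma\,\PP(|F-x|\le K)&\le C\,(K+1/\beta).\label{anti}
\end{align}
\end{cor}

Inequality (\ref{conc}) is equivalent to an exponential tail bound on the scale $\sigma+1/\beta$. Neither inequality requires knowing the size of $\sigma$.

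\section{Application -- Random assignment}

Let $C_{k,m,n}$ be the least total cost of $k$ entries of an $m\times n$ matrix, no two in the same row or column.

\begin{cor}\label{assign}
If the costs are independent with a common log-concave distribution, then $C_{k,m,n}$ is log-concave for every $k\le\min(m,n)$. When $k=m\le n$, each row may have its own log-concave cost distribution.
\end{cor}

To see this, apply Theorem~\ref{orbit} to the negated costs, with $\mathcal K$ the set of indicator vectors of $k$-matchings. Row and column permutations act transitively on $\mathcal K$, and column permutations suffice when $k=m$. For exponential costs the optimum is not constant, so it has a log-concave density. This answers W\"astlund's question.

Relabelling vertices gives the same result for the cheapest tour, and the cheapest perfect matching, in a complete graph with independent, identically distributed log-concave costs. For a spin glass $\sum_eJ_e\prod_{i\in e}s_i$ on a finite hypergraph, with $s_i=\pm1$ and independent symmetric log-concave couplings, spin flips act transitively. Its ground state energy is therefore log-concave. This includes the Gaussian Sherrington--Kirkpatrick and Edwards--Anderson models in zero field.

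\section{Application -- Directed polymers}

\subsection{Model}

Fix $d\ge1$ and $0<\beta\le\infty$. Let $\eta_1,\eta_2,\dots$ be independent copies of a centred stationary Gaussian field on $\R^d$. We assume that the field has continuous sample paths and positive variance, and that its covariance vanishes at distances greater than some $R$.

Let $V$ be the space of paths $\phi_0,\dots,\phi_L\in\R^d$ with $\phi_0=\phi_L=0$, and set
\[
\langle\phi,\psi\rangle=\sum_{t=1}^L(\phi_t-\phi_{t-1})\cdot(\psi_t-\psi_{t-1}),\qquad W(\phi)=\sum_{t=1}^{L-1}\eta_t(\phi_t).
\]
Define $F=F_L$ and $\Phi$ as in Section~\ref{qp}, integrating against $d\phi_1\cdots d\phi_{L-1}$, with $F_1=0$. Each $\eta_t$ can be translated by its own vector without changing the joint law. Hence $W$ is stationary on the whole path space, and Theorem~\ref{quad} applies.

Let $\sigma_L$ be the standard deviation of $F_L$, let $w_L=\E\max_t|\Phi_t|$, and define
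\[
\chi=\limsup_{L\to\infty}\frac{\log(1+\sigma_L)}{\log L},\qquad \xi=\limsup_{L\to\infty}\frac{\log w_L}{\log L}.
\]

\subsection{Results}

\begin{thm}\label{poly}
The path $\Phi$ is log-concave. With an absolute constant $C_0$, for all $L$ and $p\ge1$,
\begin{equation}\label{equiv}
\|F_L-\E F_L\|_p\le C_0p\,(\sigma_L+1/\beta),\qquad \big\|\max_t|\Phi_t|\big\|_p\le C_0p\,w_L.
\end{equation}
There are constants $c,C>0$, depending on $d$, $\beta$ and the law of $\eta_1$, such that for all sufficiently large $L$:
\begin{enumerate}
\item[(a)] $w_L^2\le CL(1+\sigma_L)$;
\item[(b)] $\sigma_L\le C\big(w_L^2/\ell+(1+\sigma_\ell)\log L\big)$ for every integer $1\le\ell<L/2$;
\item[(c)] $w_L^2\ge cL/(\log L)^{5/2}$.
\end{enumerate}
Consequently $\chi=2\xi-1$. If either upper limit is a limit, then so is the other.
\end{thm}

By (\ref{equiv}), the exponents do not change if they are defined through higher moments or exponential moments.

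\section{Discussion}

Convexity controls one tail of a random optimum. Centring the problem at a solution controls the other, provided the weights look the same from every solution. For assignment this gives log-concavity at every finite size. For Gaussian polymers it gives the moment comparisons needed for the scaling relation.

We do not determine $\chi$ or $\xi$, and we do not prove that the upper limits defining them are limits. The polymer argument also relies on continuous space and quadratic elastic energy, so it does not cover lattice first-passage percolation. An approximate form of (\ref{centre}) for such models would be a natural next step.

\appendix

\section*{Appendix A: Proof of Theorem \ref{orbit}}
\begin{proof}
Write $Z=Z(X)$. Invariance of $\nu$ gives $Z(\gamma^\top x)=Z(x)$ for $\gamma\in\Gamma$. Since $\PP(\log Z+G\le y)=\E\exp(-Ze^{-y})$, the density of $\log Z+G$ is
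\[
\E\big[Ze^{-y}\exp(-Ze^{-y})\big]=\int\E\exp\big(\beta\langle X,v\rangle-y-Z(X)e^{-y}\big)\,d\nu(v).
\]
Fix $v_0\in\mathcal K$ and write $v=\gamma v_0$. Then $\langle X,v\rangle=\langle\gamma^\top X,v_0\rangle$, so the expectation on the right does not depend on $v$. The density therefore equals
\[
\E\exp\big(\beta\langle X,v_0\rangle-y-Z(X)e^{-y}\big).
\]
The function $Z(x)e^{-y}$ is an integral of exponentials of linear functions of $(x,y)$, hence convex. By (F1), the density is log-concave.

The measure $\nu$ has full support, so $(\log Z+G)/\beta\to M$ almost surely as $\beta\to\infty$. By (F2), $M$ is log-concave.
\end{proof}

\section*{Appendix B: Proofs of Theorem \ref{quad} and Corollary \ref{mom}}
\begin{proof}[Proof of Theorem \ref{quad}]
First let $\beta<\infty$. For $w\in C(V)$ and $\phi\in V$, set
\[
J(w,\phi)=\int_V\exp\Big(-\beta\big[\tfrac12\|u\|^2+\langle\phi,u\rangle+w(u)-w(0)\big]\Big)du\in(0,\infty].
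\]
By H\"older's inequality $\log J$ is jointly convex. By Fatou's lemma $J$ is lower semicontinuous, hence Borel. Identity (\ref{centre}) gives
\begin{equation}\label{ZJ}
Z=e^{-\beta H(\phi)}J\big(W(\phi+\cdot),\phi\big)\qquad\text{for every }\phi.
\end{equation}

\emph{Part (i).} The function $J$ depends on $w$ only through $w-w(0)$. By (\ref{ZJ}) and stationarity of increments, the density of $\Phi$ is
\[
\E\big[e^{-\beta H(\phi)}/Z\big]=\E\big[1/J(W,\phi)\big].
\]
This is log-concave by (F1).

\emph{Part (ii).} Put $Y=\log Z+G$, so that $Y/\beta=-F+G/\beta$. The function $Ze^{-y}$ is convex in $(W,y)$. Thus $\PP(Y\le y)=\E\exp(-Ze^{-y})$ is log-concave by (F1). For the other tail,
\[
\PP(Y>y)=\int_V\E\int_y^\infty\exp\big(-\beta H(\phi)-s-Ze^{-s}\big)\,ds\,d\phi.
\]
Substitute $r=s+\beta H(\phi)$ and use (\ref{ZJ}). For each fixed $\phi$, stationarity allows us to replace $W(\phi+\cdot)$ by $W$. This gives
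\[
\PP(Y>y)=\int_V\int_\R\E\Big[\exp\big(-r-J(W,\phi)e^{-r}\big)\,\mathbf 1\big\{r-\tfrac\beta2\|\phi\|^2-\beta W(0)>y\big\}\Big]dr\,d\phi.
\]
The function $J(w,\phi)e^{-r}$ is convex, and the indicator is that of a convex set in $(w,\phi,r,y)$. By (F1), $\PP(Y>y)$ is log-concave.

\emph{Uniqueness.} The function $h\mapsto\min_\phi\{H(\phi)+\langle h,\phi\rangle\}$ is finite and concave, and each minimizer is a supergradient. The minimizer is therefore unique for almost every $h$. By Fubini's theorem, it is almost surely unique for some deterministic $h$. With $\phi=u-h$, the objective becomes $\frac12\|u\|^2+W(u-h)$ plus a constant. Stationarity of increments then gives almost sure uniqueness for $h=0$.

\emph{The case $\beta=\infty$.} Almost surely, $H$ is continuous, grows quadratically and has a unique minimizer. By Laplace's method, as $\beta\to\infty$, $F$ tends to $\min H$ and $\mu$ tends weakly to the point mass at the minimizer. Part (i) follows from (F2). In part (ii), the log-concavity inequalities pass to the limit at continuity points of the limiting distribution function, and extend to all points by right continuity.
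\end{proof}

\begin{proof}[Proof of Corollary \ref{mom}]
Let $T=-F+G/\beta$. If $T$ is constant there is nothing to prove. Otherwise let $P$ be its distribution function. The interiors of $\{P>0\}$ and $\{P<1\}$ cover $\R$, and $\log P$ and $\log(1-P)$ are concave on them. Hence $P$ is locally Lipschitz.

Let $f$ be the right derivative of $P$, choose $m$ with $P(m)=1/2$, and put $\kappa=2f(m)$. Since $f/P$ is nonincreasing, $f\le\kappa$ to the right of $m$. Since $f/(1-P)$ is nondecreasing, $f\le\kappa$ to the left of $m$. In particular $\kappa>0$. The tangent lines to $\log P$ and $\log(1-P)$ at $m$ give
\[
\PP(|T-m|>s)\le e^{-\kappa s},\qquad s\ge0.
\]
A density bounded by $\kappa$ has variance at least $1/(12\kappa^2)$. Therefore
\[
\frac1{12\kappa^2}\le\operatorname{Var}T=\sigma^2+\frac{\pi^2}{6\beta^2}\le\frac2{\kappa^2}.
\]
Jensen's inequality conditional on $W$ gives $\|F-\E F\|_p\le\|T-\E T\|_p\le2p/\kappa$, which proves (\ref{conc}). Since $\PP(|G|\le1)>1/2$,
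\[
\tfrac12\PP(|F-x|\le K)\le\PP(|T+x|\le K+1/\beta)\le2\kappa(K+1/\beta).
\]
Together with $\kappa\sigma\le\sqrt2$, this proves (\ref{anti}).
\end{proof}

\section*{Appendix C: Proof of Theorem \ref{poly}}
\begin{proof}
The comparison of parallel tubes in Step 2 follows the strategy of Chatterjee (2013) and Auffinger and Damron (2014). Bounds of the type proved in Step 3 go back to Licea, Newman and Piza (1996); see also Dembin et al.\ (2024).

\emph{Preliminaries.} By Gaussian concentration (Ledoux, 2001), the supremum of $|\eta_t|$ over a unit cube has Gaussian tails. A union bound over cubes shows that
\begin{equation}\label{sup}
\E\sup_{|x|\le r}|\eta_t(x)|\le C\sqrt{\log(2+r)},
\end{equation}
and that $N_t=\sup_x|\eta_t(x)|/(1+|x|)$ has all moments. In particular, $W$ satisfies the growth condition of Section~\ref{qp}. Log-concavity of $\Phi$ and (\ref{equiv}) now follow from Theorem~\ref{quad}, Corollary~\ref{mom} and (F3).

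The free energy is $1$-Lipschitz in $W$ for the supremum norm, and $\operatorname{Var}W(\phi)\le CL$ for every $\phi$. Gaussian concentration therefore also gives $\sigma_L\le C\sqrt L$.

For a closed set $A\subset V$, let $F_A$ be the free energy with paths restricted to $A$. When $\mu(A)>0$,
\begin{equation}\label{restrict}
F\le F_A\le F+\beta^{-1}\log\big(1/\mu(A)\big).
\end{equation}
For $\psi\in V$, a superscript $\psi$ denotes a quantity computed from $W(\cdot+\psi)$. It has the same law as the original quantity. We have
\[
H^\psi(\phi-\psi)=H(\phi)-\langle\phi,\psi\rangle+\tfrac12\|\psi\|^2,\qquad H(\phi+\psi)=H^\psi(\phi)+\langle\phi,\psi\rangle+\tfrac12\|\psi\|^2.
\]
Consequently,
\begin{equation}\label{shift}
F^\psi\le F_A+\tfrac12\|\psi\|^2-\inf_{\phi\in A}\langle\phi,\psi\rangle,\qquad F\le F_A^\psi+\tfrac12\|\psi\|^2+\sup_{\phi\in A}\langle\phi,\psi\rangle.
\end{equation}

\emph{Step 1: proof of (a).} Let $e\in V$ be a unit vector, $U=\langle\Phi,e\rangle$ and $\tau=\|U\|_2$. A centred stationary Gaussian field is invariant in law under $x\mapsto-x$, so $U$ is symmetric. By (F3) and the Paley--Zygmund inequality, $\PP(U\ge\tau/2)\ge2p_0$ for an absolute constant $p_0>0$.

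Put $A=\{\phi:\langle\phi,e\rangle\ge\tau/2\}$ and $\psi=\tau e/2$. Since $\E\mu(A)\ge2p_0$, the event $\mu(A)\ge p_0$ has probability at least $p_0$. On this event, (\ref{restrict}) and (\ref{shift}) give
\[
F-F^\psi\ge\tau^2/8-\beta^{-1}\log(1/p_0).
\]
But $\E|F-F^\psi|\le2\sigma_L$, so $\tau^2\le C(1+\sigma_L)$.

Each coordinate of $\phi_t-\phi_s$ is a linear functional of norm at most $\sqrt{|t-s|}$. By (F3),
\[
\big\||\Phi_t-\Phi_s|\big\|_4\le C\sqrt{(1+\sigma_L)|t-s|}.
\]
Put $b=\lceil\log_2L\rceil$ and extend $\Phi$ by zero up to time $2^b$. Each $\Phi_t$ is a sum of increments over dyadic intervals, with at most one of each length. There are $2^{b-j}$ such intervals of length $2^j$, so
\[
w_L\le C\sum_{j=0}^b2^{(b-j)/4}\sqrt{(1+\sigma_L)2^j}\le C\sqrt{(1+\sigma_L)L}.
\]
This proves (a). In particular, $w_L\le CL$.

\emph{Step 2: proof of (b).} For $\rho\ge1$, let $B$ be the closed ball of radius $\rho$ about $0$ in $\R^d$, and let $\mathbf e_1$ be the first coordinate vector. Set
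\[
I=\{\ell,\dots,L-\ell\},\qquad A=\{\phi:\phi_t\in B\text{ for all }t\in I\},
\]
\[
h=2\rho+R+1,\qquad \psi_t=\frac h\ell\min(t,\ell,L-t)\,\mathbf e_1.
\]
Then $\|\psi\|^2=2h^2/\ell$ and $\langle\phi,\psi\rangle=(h/\ell)(\phi_\ell+\phi_{L-\ell})\cdot\mathbf e_1$. By (\ref{shift}),
\begin{equation}\label{tube}
F^\psi\le F_A+2h^2/\ell,\qquad F\le F_A^\psi+2h^2/\ell.
\end{equation}
In this step we take $\rho=1+200w_L$. Markov's inequality gives $\E\mu(A^c)\le1/200$, and hence $\PP(\mu(A)<1/2)\le0.01$.

We next bound the effect of the first $\ell$ steps. Let $\Lambda(x)$ be the free energy of paths from $0$ at time $0$ to $x$ at time $\ell$, in the potential $\eta_1,\dots,\eta_{\ell-1}$. Define
\[
u(x)=\Lambda(x)-\frac{|x|^2}{2\ell}-\E F_\ell,\qquad D=\sup_{x\in B}|u(x)|.
\]
Subtracting the linear path $tx/\ell$ and using stationarity shows that each $u(x)$ has the law of $F_\ell-\E F_\ell$.

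The endpoint $x$ enters the energy only through $\frac12|x-\phi_{\ell-1}|^2$. Thus $\Lambda(x)-\frac12|x|^2$ is concave: it is an infimum of affine functions if $\beta=\infty$, and H\"older's inequality applies otherwise. For fixed $x$, the function $v(y)=u(y)-\frac12|y-x|^2$ is then concave. Let $\bar v_r$ be its average over the ball of radius $r$ about $x$. Jensen's inequality, and averaging $v(x)+v(y)\le2v((x+y)/2)$ over $y$, give
\[
\bar v_1\le v(x)\le2\bar v_{1/2}-\bar v_1.
\]
Hence $|u(x)|\le C+C\int_{|y-x|\le1}|u(y)|\,dy$. By H\"older's inequality, for every $q\ge1$,
\[
D\le C+C\Big(\int_{|y|\le\rho+1}|u(y)|^q\,dy\Big)^{1/q}.
\]
Take $q=\log L$, and use $\rho\le CL$ and (\ref{equiv}) at length $\ell$. We obtain
\begin{equation}\label{ED}
\E D\le C(1+\sigma_\ell)\log L.
\end{equation}
Define $\Lambda'$, $u'$ and $D'$ in the same way for the last $\ell$ steps. By time reversal, $D'$ has the law of $D$.

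Now $F_A$ is the free energy of the middle path $(\phi_t)_{t\in I}\in B^I$ with energy
\[
\Lambda(\phi_\ell)+\Lambda'(\phi_{L-\ell})+\tfrac12\sum_{t=\ell+1}^{L-\ell}|\phi_t-\phi_{t-1}|^2+\sum_{t\in I}\eta_t(\phi_t).
\]
Let $S$ be the free energy obtained by replacing both $\Lambda(x)$ and $\Lambda'(x)$ with $|x|^2/(2\ell)+\E F_\ell$. Then $|F_A-S|\le D+D'$. The variable $S$ depends only on the fields restricted to $B$, and $S^\psi$ only on the fields restricted to $B+h\mathbf e_1$. These balls are more than $R$ apart, so $S$ and $S^\psi$ are independent.

Put $K=\beta^{-1}\log2+200\,\E D$. With probability at least $0.98$, we have both $\mu(A)\ge1/2$ and $D+D'\le200\,\E D$. On this event,
\[
F_A-F\le K,\qquad |F-S|\le K.
\]
The same holds for the shifted environment. By (\ref{tube}), $|S-S^\psi|\le3K+2h^2/\ell$ with probability at least $0.96$. By independence, there is a deterministic $x$ such that $|S-x|\le3K+2h^2/\ell$ with probability at least $0.96$. Therefore
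\[
\PP\big(|F-x|\le4K+2h^2/\ell\big)\ge0.94.
\]
Inequality (\ref{anti}) gives $\sigma_L\le C(1+K+h^2/\ell)$. With (\ref{ED}), this proves (b).

\emph{Step 3: proof of (c).} Suppose first that $\beta<\infty$. For a unit vector $e$ and $s\in\R$, the shift identity gives
\[
\beta(F-F^{se})=\log\int e^{\beta s\langle\phi,e\rangle}d\mu(\phi)-\beta s^2/2.
\]
The left side has mean zero. By Jensen's inequality, $\E e^{\beta sU}\ge e^{\beta s^2/2}$, where $U=\langle\Phi,e\rangle$. Since $U$ is symmetric and has exponential tails, expansion at $s=0$ gives $\E U^2\ge1/\beta$.

The functional $\phi\mapsto\phi_t\cdot\mathbf e_1$ has squared norm $t(L-t)/L$. Taking $t=\lfloor L/2\rfloor$ and using (\ref{equiv}) gives $w_L^2\ge cL$.

Now let $\beta=\infty$. Use the objects $A,B,h,\psi$ of Step 2 with $\ell=\lfloor L/4\rfloor$ and $\rho=1+C_1w_L\log L$. By (\ref{equiv}) with $p=6\log L$, we can choose $C_1$ so that $\PP(\Phi\notin A)\le L^{-6}$.

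The difference $F_A-F$ vanishes when $\Phi\in A$. Since $0\in A$, we always have
\[
0\le F_A-F\le W(0)-W(\Phi)\le\big(2+\max_t|\Phi_t|\big)\sum_{t<L}N_t.
\]
The right side has $L^2$ norm at most $CL^2$. By the Cauchy--Schwarz inequality, $\E(F_A-F)\le C/L$. It follows from (\ref{tube}) that
\begin{equation}\label{upper}
\E|F_A-F_A^\psi|\le\frac{2h^2}{\ell}+\frac CL\le\frac{C(1+w_L^2\log^2L)}{L}.
\end{equation}

For a lower bound, condition on all $\eta_t$ with $t\ne\ell$ and on the restriction of $\eta_\ell$ to $B+h\mathbf e_1$. This determines $F_A^\psi$ and leaves the law of $\zeta=\eta_\ell|_B$ unchanged. We can write
\[
F_A=Q(\zeta)=\min_{x\in B}\{a(x)+\zeta(x)\},
\]
where the continuous function $a$ is determined by the conditioning.

Let $x_*$ be a measurable choice of minimizer and let $\zeta'$ be an independent copy of $\zeta$. For $0<\delta<1$, the field $\zeta_\delta=\sqrt{1-\delta^2}\,\zeta+\delta\zeta'$ has the law of $\zeta$. Evaluating at $x_*$ gives
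\[
Q(\zeta)-Q(\zeta_\delta)\ge-\delta\zeta'(x_*)-\delta^2\sup_B|\zeta|.
\]
The variable $\zeta'(x_*)$ is centred normal with the variance of $\eta_1(0)$. Taking positive parts and using (\ref{sup}), still under the conditioning,
\[
\E|Q(\zeta)-Q(\zeta_\delta)|\ge c\delta-C\delta^2\sqrt{\log L}.
\]
Choose $\delta$ to be a small constant multiple of $1/\sqrt{\log L}$. For every constant $z$, the left side is at most $2\E|Q(\zeta)-z|$. Taking $z=F_A^\psi$ and removing the conditioning gives
\[
\E|F_A-F_A^\psi|\ge c/\sqrt{\log L}.
\]
Comparison with (\ref{upper}) proves (c) for large $L$.

\emph{Step 4: the exponents.} We have $0\le\chi\le1/2$. Part (a) gives $2\xi-1\le\chi$, and part (c) gives $\xi\ge1/2$. This proves (\ref{kpz}) when $\chi=0$.

If $\chi>0$, apply (b) with $\ell=\lfloor L^\theta\rfloor$ for $0<\theta<1$. This gives
\[
\chi\le\max(2\xi-\theta,\ \theta\chi).
\]
Since $\theta\chi<\chi$, we have $\chi\le2\xi-\theta$. Letting $\theta\uparrow1$ proves (\ref{kpz}).

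Finally, if $\xi$ is a limit, (a) shows that $\liminf\log(1+\sigma_L)/\log L\ge2\xi-1=\chi$. Conversely, suppose that $\chi$ is a limit. If $\chi=0$, (c) shows that $\xi=1/2$ is a limit. If $\chi>0$, then $(1+\sigma_\ell)\log L=o(\sigma_L)$ for $\ell=\lfloor L^\theta\rfloor$, so (b) gives $w_L^2\ge cL^\theta\sigma_L$ for all large $L$. Letting $\theta\uparrow1$ shows that $\xi$ is a limit.
\end{proof}

\section*{References}
\small

Aldous, D. (2001). The $\zeta(2)$ limit in the random assignment problem. \emph{Random Structures \& Algorithms}, 18, 381--418.

Alexander, K. S. (2023). Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. \emph{Electronic Journal of Probability}, 28.

Auffinger, A., \& Damron, M. (2013). The scaling relation $\chi=2\xi-1$ for directed polymers in a random environment. \emph{ALEA}, 10, 857--880.

Auffinger, A., \& Damron, M. (2014). A simplified proof of the relation between scaling exponents in first-passage percolation. \emph{Annals of Probability}, 42, 1197--1211.

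Balabdaoui, F., \& Wellner, J. A. (2014). Chernoff's density is log-concave. \emph{Bernoulli}, 20, 231--244.

Baslingker, J., \& Krishnapur, M. (2024). Log-concavity in one-dimensional Coulomb gases and related ensembles. arXiv:2412.15116.

Basu, R., Sidoravicius, V., \& Sly, A. (2023). Rotationally invariant first passage percolation: Concentration and scaling relations. arXiv:2312.14143.

Borell, C. (1974). Convex measures on locally convex spaces. \emph{Arkiv f\"or Matematik}, 12, 239--252.

Chatterjee, S. (2013). The universal relation between scaling exponents in first-passage percolation. \emph{Annals of Mathematics}, 177, 663--697.

Dembin, B., Elboim, D., Hadas, D., \& Peled, R. (2024). Minimal surfaces in random environment. arXiv:2401.06768.

D\"umbgen, L., Kolesnyk, P., \& Wilke, R. A. (2017). Bi-log-concave distribution functions. \emph{Journal of Statistical Planning and Inference}, 184, 1--17.

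Kardar, M., Parisi, G., \& Zhang, Y.-C. (1986). Dynamic scaling of growing interfaces. \emph{Physical Review Letters}, 56, 889--892.

Kim, J., \& Pollard, D. (1990). Cube root asymptotics. \emph{Annals of Statistics}, 18, 191--219.

Ledoux, M. (2001). \emph{The Concentration of Measure Phenomenon}. American Mathematical Society.

Licea, C., Newman, C. M., \& Piza, M. S. T. (1996). Superdiffusivity in first-passage percolation. \emph{Probability Theory and Related Fields}, 106, 559--591.

Mordant, G. (2026). A central limit theorem for the random assignment problem. arXiv:2608.05123.

Newman, C. M., \& Piza, M. S. T. (1995). Divergence of shape fluctuations in two dimensions. \emph{Annals of Probability}, 23, 977--1005.

Paouris, G., \& Valettas, P. (2018). A Gaussian small deviation inequality for convex functions. \emph{Annals of Probability}, 46, 1441--1454.

Pr\'ekopa, A. (1973). On logarithmic concave measures and functions. \emph{Acta Scientiarum Mathematicarum}, 34, 335--343.

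Schulz, U., Villain, J., Br\'ezin, E., \& Orland, H. (1988). Thermal fluctuations in some random field models. \emph{Journal of Statistical Physics}, 51, 1--27.

W\"astlund, J. (2026). Moment generating functions in combinatorial optimization: Bipartite matching. arXiv:2602.07563.

\end{document}
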